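\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\newcommand\Z{\mathbb{Z}}
\newcommand\N{\mathbb{N}}
\newcommand\Q{\mathbb{Q}}
\newcommand\bF{\mathbb{F}}
\newcommand\bG{\mathbb{G}}
\newcommand\bL{\mathbb{L}}
\newcommand\bP{\mathbb{P}}
\newcommand\bT{\mathbb{T}}
\newcommand\cA{\mathcal{A}}
\newcommand\cD{\mathcal{D}}
\newcommand\cF{\mathcal{F}}
\newcommand\cM{\mathcal{M}}
\newcommand\cS{\mathcal{S}}
\newcommand\cV{\mathcal{V}}
\newcommand\sI{\mathscr{I}}
\newcommand\sN{\mathscr{N}}
\renewcommand\O{\mathscr{O}}
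\renewcommand\H{\mathrm{H}}
\newcommand\oR{\mathbf{R}}
\newcommand\RG{\mathbf{R}\Gamma}
\newcommand\one{\mathbf{1}}
\newcommand\ten{\otimes}
\newcommand\by{\times}
\newcommand\pt{\mathrm{pt}}
\newcommand\id{\mathrm{id}}
\newcommand\Pol{\mathrm{Pol}}
\newcommand\Poly{\mathrm{Poly}}
\newcommand\Var{\mathrm{Var}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\HHom{\underline{\mathrm{Hom}}}
\newcommand\Map{\mathrm{Map}}
\newcommand\Ext{\mathrm{Ext}}
\newcommand\Der{\mathrm{Der}}
\newcommand\Symm{\mathrm{Symm}}
\newcommand\LSymm{\mathbf{L}\mathrm{Symm}}
\newcommand\Spec{\mathrm{Spec}\,}

\begin{document}

\begin{abstract}
We show that the derived moduli stack of smooth polarised varieties over $\Z$ obeys no local constraint other than finite presentation. Every connected derived scheme of finite presentation which is affine, or projective over an affine scheme, is an open substack of it, up to the scalar automorphisms of the polarisation. The derived structure is that of simplicial rings, no prime is inverted, and no smooth or derived factor is added. The main algebraic input is that polynomial rings over $\Z$ have no natural derivations, in any cohomological degree. As an application, every smooth projective variety over a number field is stably birational to one whose tangent bundle has no cohomology.
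\end{abstract}

\title{Murphy's law for derived moduli of varieties over the integers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section*{Introduction}

Moduli spaces can be arbitrarily singular, and one purpose of derived algebraic geometry is to replace them with better behaved objects. For smooth polarised varieties this was done in \cite{Pri}. There is a derived Artin stack $\Pol$ over $\Z$, defined on simplicial commutative rings, which parametrises pairs $(X,L)$ with $X$ smooth and projective and $L$ ample. Its tangent complex is an extension of $\RG(X,T_X)[1]$ by $\RG(X,\O_X)[1]$. This is perfect, so $\Pol$ is locally of finite presentation in the derived sense, although its classical truncation is not. This property is known as hidden smoothness.

It is then natural to ask whether anything more is true. Which derived schemes actually occur as derived moduli spaces of varieties?

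For classical truncations, the answer is Vakil's Murphy's law \cite{Vak}, based on Mn\"ev's universality theorem \cite{Mne}. Every singularity of finite type over $\Z$ occurs, up to a smooth factor. An analogue for residual gerbes is proved in \cite{BL}. These theorems do not control the groups $\H^i(X,T_X)$ for $i\ge2$, still less the operations on them, so they leave the derived structure undetermined.

We prove that nothing more is true, in any characteristic, and that this holds globally.

\begin{theorem*}
Let $Z$ be a connected derived scheme of finite presentation over $\Z$ which is projective over an affine scheme. Then there are a smooth projective family $X\to Z$ of rational varieties and a polarisation $L$ for which the classifying morphism
\[
Z\by B\bG_m\to\Pol
\]
is an open immersion.
\end{theorem*}

This is Theorem \ref{main}. The factor $B\bG_m$ acts by rescaling $L$, and is present for every polarised variety. In particular, every finitely presented simplicial ring with connected spectrum is the coordinate ring of a derived moduli space. It follows that a derived singularity occurs on $\Pol$ if and only if its cotangent complex is perfect (Corollary \ref{murphy}). The theorem has content even when $Z$ is smooth, where it yields varieties with $\H^*(X,T_X)=0$ in every stable birational class over a number field (Corollary \ref{belyi}).

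The difficulty is that derived geometry remembers redundant equations. In an incidence construction, each incidence which follows from the others creates an unwanted obstruction class. Removing that class requires a homotopy, the homotopy satisfies redundant equations of its own, and so on. We need this process to stop after finitely many steps. Over $\Z$, we also need it to reproduce simplicial rings, with their divided powers and Frobenius-twisted operations, rather than some deformation of their theory.

We deal with the first problem by adjoining to a diagram every finite piece of data which leaves its derived moduli unchanged. The result is an $\infty$-category $\cS$, in which the affine line is a ring up to homotopy. The second problem then becomes that of making this ring structure coherent. The obstructions are natural derivations of polynomial rings, and Theorem \ref{rigid} shows that these vanish in all degrees. This is not formal. In characteristic $p$, the additive group has self-extensions in arbitrarily high degrees \cite{Bre}. They cancel except for a single class in degree $2$, which is accounted for by the extension $\Z/p^2\to\bF_p$.

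That calculation rests on the functor cohomology of Franjou, Friedlander, Scorichenko and Suslin \cite{FFSS}, and on a comparison theorem of Djament and Touz\'e \cite{DT}. Related rigidity results for the ring stack governing de Rham cohomology appear in \cite{Mon} and \cite{LM}. The device of recording subvarieties by blowing them up is classical, and is used for lifting problems in \cite{LS} and \cite{AZ}.

The paper is organised in five sections. Section \ref{varsn} replaces a finite diagram of projective varieties with a single variety having the same derived moduli. Section \ref{polysn} replaces a diagram of polynomial maps with a diagram of projective varieties. Section \ref{dersn}, which can be read independently, proves the vanishing theorem. Section \ref{rigsn} uses it to enlarge any finite diagram of polynomial maps over $\Z$ to a rigid one. Section \ref{mainsn} presents a flag bundle over $Z$ as an open part of the limit of such a diagram, and ends with the main theorem and some examples.

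\tableofcontents

\section{Diagrams of varieties}\label{varsn}

\subsection{Background}

Derived schemes are modelled on simplicial commutative rings, as in \cite{hag2}. Limits of stacks and of complexes are homotopy limits. A derived scheme is \emph{of finite presentation} if it is quasi-compact and locally of finite presentation over $\Z$. Its cotangent complex is then perfect, and the sheaves $\pi_i\O$ are coherent.

\begin{definition}
For a simplicial ring $B$, let $\Var(B)$ be the $\infty$-category of smooth proper derived $B$-schemes. For a finite simplicial set $K$, let $\cV^K(B)$ be the space of functors $K\to\Var(B)$. Write $\cV:=\cV^{\Delta^0}$.
\end{definition}

Deformations of $X$ are governed by $\RG(X,T_X)[1]$, and those of a morphism $f\colon X\to X'$ between fixed schemes by $\RG(X,f^*T_{X'})$ (\cite{Pri} Theorem 3.32 and Example 3.37). Hence $\cV^K$ has a perfect tangent complex. For a diagram $X_\bullet$ indexed by a finite poset, it is
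\begin{equation}\label{end}
\bT(X_\bullet)=\int_{a\le b}\RG(X_a,T_{X_b})[1].
\end{equation}
Here the integral is the homotopy end, i.e.\ the limit over the twisted arrow category, and we omit pullbacks from the notation.

The stacks $\cV^K$ need not be algebraic. We call a morphism \emph{\'etale} if it induces a quasi-isomorphism of tangent complexes. This can be tested at geometric points.

We use two standard facts. First, every finite simplicial set $K$ is a localisation of a finite poset $P$ (\cite{Ker} Tag 02MD and its proof). Likewise, the poset of non-empty chains in $P$, ordered by reverse inclusion, localises to $P$ by taking minima. Since invertibility is an open condition, a localisation induces an open immersion $\cV^K\to\cV^P$.

Secondly, birational morphisms $f$ of smooth projective varieties over an algebraically closed field $k$ satisfy $\oR f_*\O=\O$, and smooth projective rational varieties satisfy $\RG(\O)=k$. See \cite{CR} for positive characteristic.

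\begin{definition}\label{univdef}
Let $Y$ be a connected derived scheme of finite presentation. A \emph{marked family} is a smooth projective morphism $X\to Y$ whose fibres are rational over their residue fields, together with line bundles on $X$ giving a basis for the Picard group of every geometric fibre. An isomorphism between geometric fibres is \emph{marked} if it respects these bases.

Say that a $K$-diagram of marked families is \emph{universal} if
\begin{enumerate}
\item[(U1)] the morphism $Y\to\cV^K$ is \'etale;
\item[(U2)] for $k$ algebraically closed and $y,y'\in Y(k)$, a marked isomorphism between the diagrams at $y$ and $y'$ exists only when $y=y'$, and is then the identity.
\end{enumerate}
\end{definition}

Suppose that $f\colon X\to X'$ is a morphism of marked families with $f_*\O=\O$ on fibres. Then marked isomorphisms descend along $f$, because a fibre of $X'$ is recovered from the section ring of the pullback of an ample bundle.

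\subsection{From diagrams to varieties}

\begin{definition}
Let $P$ be a finite set. A contravariant diagram $I\mapsto S_I$ in $\Var(B)$, indexed by the subsets of $P$, is \emph{clean} if on each geometric fibre:
\begin{enumerate}
\item the $S_{\{p\}}$ are subvarieties of $S_\emptyset$ which are simultaneously coordinate subspaces in \'etale local coordinates;
\item $S_I=\bigcap_{p\in I}S_{\{p\}}$, and this is connected or empty;
\item for $p\notin I$, the subvariety $S_{I\cup\{p\}}\subset S_I$ is empty or has codimension at least $2$.
\end{enumerate}
\end{definition}

\begin{lemma}\label{blowup}
Fix an order on $P$. Blowing up the strict transforms of the $S_{\{p\}}\subset S_\emptyset$ in turn defines an \'etale morphism from the stack of clean diagrams to $\cV$.
\end{lemma}
\begin{proof}
Let $p$ be the first element. For $I\subset P\setminus\{p\}$, let $\tilde S_I$ be the blow-up of $S_I$ along $S_{I\cup\{p\}}$. Blow-ups exist in derived families, commute with base change, and are functorial when the centre is the classical preimage of the centre \cite{KR}. So $\tilde S_\bullet$ is a diagram, and the standard charts show that it is clean. By induction it suffices to show that $\bT(S_\bullet)\to\bT(\tilde S_\bullet)$ is a quasi-isomorphism.

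Compute the end \eqref{end} first in the direction of $p$. For a morphism of pairs $(A'\subset A)\to(B'\subset B)$ in the diagram, this gives
\[
\RG(A,T_B)\by_{\RG(A',T_B)}\RG(A',T_{B'})=\RG\bigl(A,\ker(T_B|_A\to N_{B'/B}|_{A'})\bigr).
\]
Let $\pi$ denote the blow-ups, and $j$ the inclusion of the exceptional divisor. There is an exact sequence
\[
0\to T_{\tilde B}\to\pi^*T_B\to j_*\bigl(\pi^*N_{B'/B}/\O(-1)\bigr)\to0,
\]
which remains exact on $\tilde A$. Since $A'$ has codimension at least $2$, the sheaf $\O(-1)$ on its exceptional divisor has no direct images. Therefore
\[
\oR\pi_*(T_{\tilde B}|_{\tilde A})=\ker(T_B|_A\to N_{B'/B}|_{A'}).
\]
The tangent map of the blow-up construction is local on $A$, and is the identity away from $A'$. It is therefore this isomorphism.
\end{proof}

\begin{proposition}\label{single}
If $Y$ carries a universal $K$-diagram for some finite $K$, then it carries a single universal marked family.
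\end{proposition}
\begin{proof}
We may assume that the diagram $X_\bullet$ is indexed by a finite poset $P$. Write $f_{pq}$ for its maps, and adjoin a maximal element $\infty$ with $X_\infty=Y$.

\emph{Step 1: closed immersions.} Set
\[
U_\infty=\prod_{q\in P}X_q,\qquad U_p=\{x\in U_\infty: x_q=f_{pq}(x_p)\text{ for all }q>p\},
\]
with products taken over $Y$. Thus $U_p\cong X_p\by\prod_{q\not\ge p}X_q$, and $U_\bullet$ is a diagram of closed immersions mapping to $X_\bullet$. The tangent complex of the combined diagram $U_\bullet\to X_\bullet$ is the fibre product of
\[
\bT(U_\bullet)\to\int_{a\le b}\RG(U_a,T_{X_b})[1]\leftarrow\bT(X_\bullet).
\]
The second map is a quasi-isomorphism, by the K\"unneth formula.

For the first, note that $T_{U_b/X_b}=\bigoplus_{q\not\ge b}T_{X_q}$. So its fibre is a direct sum over $q\in P$. The $q$th summand is a shift of the fibre of
\[
\RG(U_\infty,T_{X_q})\to\RG(U_q,T_{X_q}),
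\]
and both terms equal $\RG(X_q,T_{X_q})$. Hence $U_\bullet$ satisfies (U1).

\emph{Step 2: separating the subvarieties.} Let $e$ run over the singletons and the incomparable pairs in $P$. Let $R_e$ be the blow-up of $\bP^2_\Z$ at $4-|e|$ of the four points of the standard frame, and label the remaining points $r_p$, for $p\in e$. For a chain $I\subset P$, set $R_{e,I}=\{r_p\}$ if $I\cap e=\{p\}$, and $R_{e,I}=R_e$ if $I\cap e=\emptyset$.

The chains containing $p$ form a contractible poset. So $\bT(R_{e,\bullet})$ is the cone of
\[
\RG(R_e,T_{R_e})\to\bigoplus_{p\in e}T_{R_e,r_p}.
\]
This vanishes, because $\mathrm{PGL}_3$ acts simply transitively on frames.

Put $S_I=U_{\min I}\by\prod_eR_{e,I}$ if $I$ is a chain, with $\min\emptyset=\infty$, and put $S_I=\emptyset$ otherwise. The $U_p$ along a chain are nested, so $S_\bullet$ is clean. By the K\"unneth formula and invariance under localisation, $\bT(S_\bullet)\simeq\bT(U_\bullet)$. Lemma \ref{blowup} now gives a family $X$ satisfying (U1). We mark it using the markings of the factors and the exceptional divisors.

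\emph{Step 3: isomorphisms.} A marked isomorphism between fibres of $X$ descends through each blow-up, preserving its centre. It therefore gives an isomorphism between fibres of $S_\emptyset$ preserving each $S_{\{p\}}$. This in turn descends to every factor. On $R_e$ it fixes a frame, so is the identity. On the $X_q$ it commutes with the $f_{pq}$, since it preserves the $U_p$. Thus (U2) for $X$ follows from (U2) for $X_\bullet$.
\end{proof}

\section{Diagrams of polynomial maps}\label{polysn}

\subsection{Maps of bounded degree}

\begin{definition}
Let $\cD$ be the category whose objects are the integers $r\ge0$, and whose morphisms $r\to s$ are $s\by r$ matrices over $\N$.

For a ring $B$, define a category $\cF(B)$ over $\cD$ as follows. An object over $r$ is a tuple $(V_1,\dots,V_r)$ of torsors under vector bundles on $\Spec B$, which we call its \emph{blocks}. A morphism over a matrix $d$ is a map $\prod_bV_b\to\prod_cV'_c$ whose $c$th component has degree at most $d(c,b)$ in the variables of $V_b$. The matrix $d$ is part of the data, and we call it the \emph{degree}.
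\end{definition}

The morphisms of degree $d$ are represented by an affine bundle $\HHom_d(V,V')$. So the simplices of $\cF$ above a given simplex of $\cD$ form a smooth Artin stack. These stacks satisfy the Segal conditions, with fibre products along smooth maps. Evaluating them on simplicial rings $B$ therefore defines $\infty$-categories $\cF(B)$ over $\cD$.

For a finite simplicial set $K$ over $\cD$, let $\cF^K$ be the derived Artin stack of lifts of $K$ to $\cF$. Call a $K$-diagram in $\cF(Y)$ \emph{universal} if $Y\to\cF^K$ is \'etale and (U2) holds for all isomorphisms.

\subsection{Compactification}

Polynomial maps need not extend to projective completions. We compactify their graphs instead.

\begin{proposition}\label{compact}
If $Y$ carries a universal $K$-diagram in $\cF$, then it carries a universal marked family.
\end{proposition}
\begin{proof}
By Proposition \ref{single}, it suffices to construct a universal diagram of marked families. We may assume that $K$ is a finite poset $P$. Write $I_p$ for the set of blocks at $p$, and $V_p=\prod_{b\in I_p}V_b$. Let $y_b$ denote the coordinates on $V_b$, and set $W=\prod_pV_p$. The letters $\sigma,\tau$ denote chains in $P$, possibly empty.

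Let $\cM_\sigma$ be the stack parametrising all of the blocks, together with the maps along $\sigma$. It is smooth and classical, and $\cF^P=\varprojlim_\sigma\cM_\sigma$. Each simplex of our diagram will be built over a single $\cM_\sigma$, by ordinary algebraic geometry. The compatibilities between them are thus identities between morphisms of classical schemes, and the constructions glue over $\cF^P$.

\emph{Step 1: ambient spaces.} We define a compactification $W_\tau$ of $W$ as an iterated projective bundle, adding the blocks in an order compatible with $P$. For $c\in I_q$, put
\[
N_c=\sum_{b\in I_p}d(c,b)H_b
\]
if $q\in\tau$ has an immediate predecessor $p$ in $\tau$, and $N_c=0$ otherwise. The next stage is the projective completion of the affine bundle $V_c(N_c)$, whose sections are sections of $V_c$ with poles bounded by $N_c$. Let $\infty_c$ be its divisor at infinity, and set $H_c=N_c+\infty_c$.

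The boundary $\sum_c\infty_c$ has simple normal crossings. The fractional ideal $\O(H_c)$ is generated by $\O(N_c)$ and the coordinates $y_c$. Since degrees multiply, we have $N_c\ge\sum_{b\in I_p}d(c,b)H_b$ for \emph{every} $p<q$ in $\tau$.

By a \emph{modification} we mean a sequence of blow-ups of boundary strata. Any ideal generated by boundary monomials becomes invertible on a modification \cite{Gow}. We claim that for $\tau\subset\tau'$, some modification of $W_\tau$ maps to $W_{\tau'}$, extending the identity of $W$.

Suppose that a modification maps to the stages of $W_{\tau'}$ before $c$, and that on it $H'_b\ge H_b$ for the earlier blocks $b$. Then $N'_c\ge N_c$. So $y_c$ and $\O(N'_c)$ generate the monomial fractional ideal $\O(H_c)+\O(N'_c)$. Once this is invertible, the map extends to the next stage, with $H'_c\ge H_c$. This proves the claim.

For each sequence $\tau_\bullet=(\tau_0\subsetneq\dots\subsetneq\tau_m)$, we may now choose a modification $W_{\tau_\bullet}$ of $W_{\tau_0}$ which maps to $W_{\tau'_\bullet}$ for all non-empty subsequences $\tau'_\bullet$. This is done by induction on $m$, starting from $W_{\tau_0}$ itself, and uses that boundary strata pull back to monomial ideals. Also choose a modification $W^+$ of $W_\emptyset$ mapping to every $W_{\tau_\bullet}$. All these maps commute, as they extend the identity of $W$. They are equivariant for the affine groups of the blocks, so are defined over $\cM_\emptyset$.

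\emph{Step 2: graphs.} On $W_\tau$, let $E_q=\bigoplus_{c\in I_q}\vec V_c\ten\O(H_c)$, where $\vec V_c$ is the vector bundle underlying $V_c$. For $\sigma\subset\tau$ with minimum $p$, let $U_{\sigma,\tau}\subset W_\tau$ be the zero locus of the section
\[
\bigl(y_q-f_{pq}(y_p)\bigr)_q\quad\text{of}\quad\bigoplus_{q\in\sigma\setminus\{p\}}E_q.
\]
Put $U_{\emptyset,\tau}=W_\tau$.

After locally choosing origins in the blocks, translation by the $f_{pq}(y_p)$ is an automorphism of $W_\tau$. It preserves each boundary divisor, and carries a coordinate subvariety to $U_{\sigma,\tau}$. So $U_{\sigma,\tau}$ is smooth and transverse to the boundary strata, and meets each in a connected or empty set.

For $\sigma\subset\tau_0$, the preimage $U_{\sigma,\tau_\bullet}$ of $U_{\sigma,\tau_0}$ in $W_{\tau_\bullet}$ is therefore smooth. It is the closure of its intersection with $W$, and its normal bundle is pulled back from $W_{\tau_0}$. It compactifies an affine space, so is marked by its boundary divisors.

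Order the pairs $(\sigma,\tau_\bullet)$ by reverse inclusion in both variables. The $U_{\sigma,\tau_\bullet}$ form a diagram on this poset. Adjoin $W^+$ as a vertex mapping to those with $\sigma=\emptyset$, and adjoin an edge for the inclusion in $W^+$ of each boundary divisor. Call the resulting simplicial set $Q$. We have constructed a morphism $\cF^P\to\cV^Q$.

\emph{Step 3: this morphism is \'etale.} For a set $\Sigma$ of chains closed under taking subchains, let $Q_\Sigma\subset Q$ omit the vertices with $\sigma\notin\Sigma$. We show by induction that
\[
\varprojlim_{\sigma\in\Sigma}\cM_\sigma\to\cV^{Q_\Sigma}
\]
is \'etale.

For $\Sigma=\{\emptyset\}$, the maps between ambient spaces are birational and $W^+$ is initial among them. So by \eqref{end} they contribute $\RG(W^+,T)[1]$. Adding the boundary divisors gives
\[
\RG(W^+,T(-\log))[1]=\RG(W_\emptyset,T(-\log))[1].
\]
This is the shifted Lie algebra of the product of the affine groups, which is the tangent complex of $\cM_\emptyset$.

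Now add a non-empty chain $\sigma=(p_0<\dots<p_n)$ whose proper subchains lie in $\Sigma$. The vertices receiving a map from a new vertex are the $(\sigma',\tau_\bullet)$ with $\sigma'\subset\sigma\subset\tau_0$. By \eqref{end} and the normal bundle sequences, the relative tangent complex on the right is
\[
\int_{\tau'_\bullet\supset\tau_\bullet}\RG\Bigl(U_{\sigma,\tau'_\bullet},\ \operatorname*{tfib}_{\sigma'\subset\sigma}N_{\sigma',\tau_\bullet}\Bigr).
\]
Here $N_{\sigma',\tau_\bullet}$ is the normal bundle of $U_{\sigma',\tau_\bullet}$, and $\operatorname{tfib}$ is the total fibre of a cube.

The integrand is constant in $\tau'_\bullet$, by birational invariance. It inverts the arrows which fix $\tau_0$. The end is thus a limit over the poset $\{\tau_0\supset\sigma\}$, which has initial object $\sigma$. So the map on relative tangent complexes is the total fibre of the Kodaira--Spencer map of cubes
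\[
T_{\cM_{\sigma'}/\cM_\emptyset}\to\RG(U_{\sigma,\sigma},N_{\sigma',\sigma}),\qquad\sigma'\subset\sigma.
\]

Both cubes vanish if $n=0$, so let $n\ge1$. The variety $U_{\sigma,\sigma}$ is a product of projective spaces, one for each block at $p_0$ and one for each block outside $\sigma$. On it, $H_c=\sum_{b\in I_{p_0}}d(c,b)\infty_b$ for $c\in I_{p_n}$. Therefore
\[
\RG(U_{\sigma,\sigma},E_{p_n})=\HHom_d(V_{p_0},\vec V_{p_n}).
\]

Take fibres of the two cubes in the direction of $p_n$. At $\sigma'=\emptyset$ we get $0$. At a non-empty $\sigma'\subset\sigma\setminus\{p_n\}$, we get the precomposition map
\[
\HHom_d(V_{\max\sigma'},\vec V_{p_n})\to\HHom_d(V_{p_0},\vec V_{p_n}),
\]
where in each case $d$ is the degree of the corresponding arrow. Next take fibres in the direction of $p_0$. The only surviving term is the identity map of $\HHom_d(V_{p_0},\vec V_{p_n})$. This completes the induction.

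\emph{Step 4: isomorphisms.} A marked isomorphism of $Q$-diagrams respects the factors of $W_\emptyset$ and its boundary. So it is given by affine isomorphisms of the blocks, and these determine it on every vertex. They commute with the $f_{pq}$, because the graphs are preserved. This proves (U2).
\end{proof}

\section{Natural derivations}\label{dersn}

\begin{definition}
Let $\Poly$ be the category of finitely generated polynomial rings over $\Z$. For an abelian group $M$, set
\[
\Theta(M)=\int_{C\to C'\text{ in }\Poly}\Der(C,C'\ten M).
\]
Its cohomology is the Baues--Wirsching cohomology of $\Poly$ with these coefficients.

Let $\Poly_r$ be the category of $\Z^r$-graded polynomial rings on finitely many homogeneous generators. Let $\Poly_+\subset\Poly_1$ consist of those generated in positive degrees. Define $\Theta_r(M)$ and $\Theta_+(M)$ by the same formula over these categories, allowing all derivations. Given a grading on $M$, the derivations of degree $0$ give direct summands $\Theta^0_r(M)$ and $\Theta^0_+(M)$.
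\end{definition}

For a field $k$, regard $\O\colon B\mapsto B$ and $\Omega\colon B\mapsto\Omega_{B/k}$ as functors on finitely generated polynomial $k$-algebras.

\begin{lemma}\label{adj}
We have $\Theta_r(M)\simeq\Theta(M)\oplus M^r$ and $\Theta_+(M)\simeq\Theta(M)\oplus M$, the second summands being given by Euler derivations. For a field $k$, there is an exact triangle
\[
\oR\Hom_\O(\Omega,\O)\to\Theta(k)\to\oR\Hom_k(\bL^{k/\Z},k).
\]
\end{lemma}
\begin{proof}
The space underlying $\Theta(M)[i]$ is that of natural sections of $C\oplus(C\ten^{\mathbf L}M)[i]\to C$. The identity functor of simplicial rings is left Kan extended from $\Poly$, so we may let $C$ range over all simplicial rings. The same holds for graded rings and for $k$-algebras.

For an adjunction $j^*\dashv j_*$, natural transformations $\id\to F\circ j^*$ correspond to natural transformations $j_*\to F$. Take $j^*$ to forget the grading. Its right adjoint is $B\mapsto B[\Z^r]$ in the first case, and $B\mapsto\Z\oplus sB[s]$ in the second. So $\Theta_r(M)$ and $\Theta_+(M)$ are the complexes of natural derivations $j_*B\to B\ten M$, taken along the counit. In the second case the counit sends $s$ to $1$, so factors through the localisation $B[s^{\pm1}]$. The first claims follow, since the cotangent complex of $B[\Z^r]$ restricts to $\bL^{B/\Z}\oplus B^r$.

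Taking $j^*=-\ten^{\mathbf L}k$ instead identifies $\Theta(k)$ with the complex of natural $\Z$-linear derivations $B\to B$ of $k$-algebras. The triangle then comes from $\bL^{k/\Z}\ten_kB\to\bL^{B/\Z}\to\Omega_{B/k}$.
\end{proof}

\subsection{Calculation over a field}

Let $k$ be either $\Q$ or an algebraic closure of $\bF_p(t)$. Consider $\Ext$ groups in the category of all functors from finite-dimensional $k$-vector spaces to $k$-vector spaces. Write $I$ for the inclusion functor, $S^d$ for symmetric powers, and $\Gamma^\lambda=\bigotimes_i\Gamma^{\lambda_i}$ for products of divided powers. Set $E=\Ext^*(I,I)$. We use the following results.
\begin{enumerate}
\item[(E1)] In characteristic $p$, the space $E$ has dimension $1$ in each even degree $\ge0$, and vanishes in odd degrees. For $k=\Q$, we have $E=k$.
\item[(E2)] For $|\lambda|=d$, the cup product $E^{\ten d}\to\Ext^*(I^{\ten d},S^d)\to\Ext^*(\Gamma^\lambda,S^d)$ identifies the last group with $\bigotimes_iS^{\lambda_i}E$.
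\end{enumerate}
In characteristic $p$, \cite{FFSS} Theorems 1.7 and 4.5 give these statements for the colimit over Frobenius twists of $\Ext$ groups of strict polynomial functors. By \cite{DT} Theorem 1, that colimit agrees with the groups above over any infinite perfect field. Over $\Q$, polynomial functors are semisimple and have no higher extensions in the category of all functors \cite{Dja}.

\begin{proposition}\label{field}
The group $\Ext^i_\O(\Omega,\O)$ is $k$ if $i=2$ and $k$ has characteristic $p$. In all other cases it is $0$.
\end{proposition}
\begin{proof}
For a functor $N$ from polynomial $k$-algebras to vector spaces, write $\H(N)=\Ext^*(N,\O)$. Multiplication on $\O$ gives cup products. The functor $\Phi\mapsto\Phi(\O)$ is exact and left adjoint to restriction along $\Symm$, so
\[
\H(\Phi(\O))=\Ext^*(\Phi,\Symm).
\]
If $\Phi$ is strict polynomial of degree $d$, only $S^d$ contributes. Indeed, a scalar of infinite order acts with different eigenvalues on the other summands. Let $D$ be the graded dual of $E=\H(\O)$.

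\emph{Step 1.} We claim that
\begin{equation}\label{formula}
\H(\Phi(\O))\cong\Phi(D)^\vee
\end{equation}
for every direct sum $\Phi$ of strict polynomial functors, naturally in $\Phi$ and compatibly with tensor products. This is a form of \cite{Tou} Theorem 5.6; we include the argument because we need its naturality.

For $\Phi=\Gamma^\lambda$, the isomorphism is (E2). It is natural because any map $\Gamma^\lambda\to\Gamma^\mu$ extends to the injective object $I^{\ten d}$, where it is a linear combination of permutations. A general $\Phi$ has a resolution by sums of the $\Gamma^\lambda$. This remains exact on $D$, so the resulting spectral sequence collapses to give \eqref{formula}. Compatibility with tensor products can be checked on the $\Gamma^\lambda$.

\emph{Step 2.} The multiplication $m\colon\Symm(\O)\to\O$ induces a map $m_D\colon\Symm(D)\to D$. Under \eqref{formula}, the map $\Phi(m)$ induces the dual of $\Phi(m_D)$. For tensor powers, this is compatibility with tensor products. It follows for every $\Phi$, since both sides of \eqref{formula} are exact in $\Phi$, and $\Phi$ is a subquotient of a sum of tensor powers. In particular $D$ is a graded commutative algebra, augmented by $\id\in E^0$.

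In characteristic $p$, we claim that $D=k[u]$ with $|u|=2$. By (E1), it suffices to show that the Frobenius map $D^{(1)}\to D$ is injective. Classes in $\H(\O)$ commute with the relative Frobenius, as it is a natural map of $k$-algebras. So the dual of $D^{(1)}\to D$ is the map
\[
\Ext^*(I^{(1)},I^{(1)})\to\Ext^*(I^{(1)},S^p)
\]
induced by $I^{(1)}\subset S^p$. This is surjective, by the following argument from \cite{FLS} and \cite{FS}.

Apply $\Ext^*(I^{(1)},-)$ to the de Rham complex $S^p\to S^{p-1}\ten\Lambda^1\to\dots\to\Lambda^p$. The inner terms contribute nothing, as $I^{(1)}$ is additive. By \eqref{formula}, the term $S^p$ contributes in degrees $0$ modulo $2p$. By the Koszul complex, $\Lambda^p$ then contributes in total degrees $-1$ modulo $2p$. So the hyper-$\Ext$ surjects onto $\Ext^*(I^{(1)},S^p)$. The de Rham complex has cohomology $I^{(1)}$ in degrees $0$ and $1$, so by (E1) every even hyper-$\Ext$ class comes from $I^{(1)}\subset S^p$. This proves the claim.

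\emph{Step 3.} The cotriple resolution $\Symm^{\circ(n+1)}(\O)$ of $\O$ gives a resolution of $\Omega$ by the $\O$-modules $\O\ten\Symm^{\circ n}(\O)$. We obtain a first quadrant spectral sequence
\[
E_1^{n,*}=\H(\Symm^{\circ n}(\O))=\Symm^{\circ n}(D)^\vee\implies\Ext^*_\O(\Omega,\O).
\]

By Steps 1 and 2, every coface except the zeroth is the corresponding coface of $\Der(\Symm^{\circ(\bullet+1)}(D),k)$. For the zeroth, write $N=\Symm^{\circ(n-1)}(\O)$, with structure map $\epsilon\colon N\to\O$. It sends $\alpha\in\H(N)$ to the class on $\Symm(N)$ whose pullback to each $N^{\ten d}$ is
\[
\sum_{i=1}^d\epsilon^{\cup(i-1)}\cup\alpha\cup\epsilon^{\cup(d-i)}.
\]
These pullbacks determine the class, by \eqref{formula}. So this coface also agrees.

Hence $E_2$ is the Andr\'e--Quillen cohomology of $D$ with coefficients in $k$. It is spanned by $\partial/\partial u$ in characteristic $p$, and is zero over $\Q$.
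\end{proof}

\begin{corollary}\label{fieldcor}
For these fields, $\Theta(k)\simeq0$.
\end{corollary}
\begin{proof}
For $k=\Q$, this follows from Lemma \ref{adj}. In characteristic $p$ we have $\bL^{k/\Z}\simeq k[1]$. So we need only show that the class of $W_2(k)$ has non-zero image in $\Ext^2_\O(\Omega,\O)$.

If the image were zero, polynomial $k$-algebras would have functorial flat lifts to $W_2(k)$. Taking cotangent spaces at the origin would give a functor from finite-dimensional $k$-vector spaces to free $W_2(k)$-modules, lifting the identity. By Nakayama's lemma it would preserve direct sums, and so be additive. This would force $p=0$ in $W_2(k)$.
\end{proof}

\subsection{Arbitrary coefficients}

The complex $\Theta(M)$ is built from products of infinite direct sums, so the universal coefficient theorem does not apply to it directly. We pass through graded rings.

\begin{theorem}\label{rigid}
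For every abelian group $M$, we have $\Theta(M)\simeq0$. For every $\Z^r$-graded abelian group $M$, we have $\H^i\Theta^0_r(M)=0$ for all $i>0$.
\end{theorem}
\begin{proof}
Place $M$ in degree $0$. For $C\to C'$ in $\Poly_+$, the derivations $C\to C'$ of degree $0$ form a free abelian group of finite rank. So $\Theta^0_+(M)=\Hom(N,M)$ for a complex $N$ of free abelian groups, independent of $M$. The Euler derivation is a map $N\to\Z$. By Lemma \ref{adj} and Corollary \ref{fieldcor}, it is a quasi-isomorphism after tensoring with $\Q$ or any $\bF_p$. It is therefore a quasi-isomorphism, and $\Theta^0_+(M)\simeq M$.

Taking the degree $0$ component of a natural derivation gives a map $\Theta(M)\to\Theta^0_+(M)$. Conversely, a natural graded derivation can be evaluated on $\Z\oplus sB[s]$, extended to the localisation $B[s^{\pm1}]$, and restricted to the degree $0$ part $B$. This gives a map $\Theta^0_+(M)\to\Theta(M)$.

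The composite is the identity of $\Theta(M)$, by naturality for the graded maps
\[
\Z\oplus sB[s]\to B[s^{\pm1}]\leftarrow B.
\]
The second map kills Euler derivations, so $\Theta(M)\simeq0$. The final statement follows from Lemma \ref{adj}.
\end{proof}

\section{Rigidifying diagrams}\label{rigsn}

Fix $G=\bG_m^r$ over $\Z$, and write $L^\chi$ for the line bundle on $BG$ attached to $\chi\in\Z^r$. The category $\cF(BG)$ is an ordinary category, whose blocks are affine spaces over $\Z$ with a $G$-action. We regard $\Poly_r^{\mathrm{op}}$ as the category of sums of the $L^\chi$, with equivariant polynomial maps.

Let $K_0\to\cF(BG)$ consist of the block $0$ of rank zero, with its degree $1$ inclusions as the origins of the $r$ standard line bundles. Then $BG\to\cF^{K_0}$ is an open immersion.

\subsection{Saturation}

\begin{definition}
Take an inclusion $K\subset K'$ of finite simplicial sets over $\cF(BG)$. Call it \emph{harmless} if, at each geometric point of $BG$, the map $\cF^{K'}\to\cF^K$ is \'etale and injective on automorphism groups.
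\end{definition}

The second condition is automatic if $K'$ has no new vertices. Harmless inclusions are stable under composition and pushout, and include the inner horn inclusions.

The small object argument gives a factorisation
\[
K_0\to\cS\to\cF(BG),
\]
in which the second map has the right lifting property for all harmless inclusions. Thus $\cS$ is an $\infty$-category. By construction, every finite simplicial subset of $\cS$ lies in a finite $K$ for which $K_0\subset K$ is harmless.

We use the words block and degree in $\cS$ according to images in $\cF(BG)$. Write $\Map_d$ for the space of morphisms of degree $d$ in $\cS$, and $\HHom_d$ for the corresponding affine bundle over $BG$.

\begin{lemma}\label{transfer}
Let $K\subset K'\subset K''$ be finite simplicial sets over $\cD$ with the same vertices, and take $K\to\cS$. Suppose that $\cF^{K''}\to\cF^{K'}$ becomes an equivalence after base change along $BG\to\cF^K$. Then restriction, from the space of extensions $K''\to\cS$ over $\cD$ to the space of extensions $K'\to\cS$ over $\cD$, is a trivial fibration.
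\end{lemma}
\begin{proof}
We must extend maps to $\cS$ along
\[
(K'\by\Delta^n)\cup(K''\by\partial\Delta^n)\subset K''\by\Delta^n.
\]
By hypothesis, the image in $\cF(BG)$ extends uniquely, and it is constant in the direction of $\Delta^n$. At this diagram, the stacks attached to both sides are \'etale over $\cF^{K'}$. So the inclusion is harmless.
\end{proof}

In particular, if composition with a morphism of $\cS$ induces an isomorphism on bundles $\HHom_d$, then it induces an equivalence on the spaces $\Map_d$. By Yoneda's lemma, \emph{a morphism of $\cS$ is invertible whenever its image is}.

\begin{lemma}\label{constr}
Each of the following constructions lifts to $\cS$, and every lift has the same universal property for the spaces $\Map_d$.
\begin{enumerate}
\item[(a)] Finite products, given by concatenating tuples. The final object $\pt$ is the empty tuple.
\item[(b)] The block $0$, with $\HHom_d(X,0)$ trivial, and direct sums of blocks, with
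\[
\HHom_d(X,V\oplus V')=\HHom_d(X,V)\by\HHom_d(X,V').
\]
\item[(c)] Pushouts along closed immersions, in the category of blocks and maps of degree $1$.
\item[(d)] The Veronese map $X\to X^{[d]}$ to a single block, given by the non-constant monomials of multidegree at most $d$. It satisfies $\HHom_1(X^{[d]},V)=\HHom_d(X,V)$ for all blocks $V$.
\end{enumerate}
Moreover:
\begin{enumerate}
\item[(e)] if a map $U\by X\to V$ of degree $(1,d)$ in $\cS$ induces an isomorphism $\HHom(\pt,U)\to\HHom_d(X,V)$, then it induces an equivalence $\Map(\pt,U)\to\Map_d(X,V)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Each universal property is an isomorphism of affine bundles, and the only fibre products involved are along smooth maps. So it holds over every simplicial ring, and is an open condition on the cone or cocone. Adjoining that cone or cocone is therefore harmless, which gives the lifts. Their universal properties follow from Lemma \ref{transfer}.

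For (e), consider the finite diagram consisting of a map $u\colon\pt\to U$, the map $(u,\id)\colon X\to U\by X$ with its two projections, and the composite $X\to V$. Lemma \ref{transfer} applies both to the map which remembers only $u$, and to the map which remembers only the composite.
\end{proof}

\subsection{The affine line is a ring up to homotopy}

Consider the $\infty$-category of \emph{pointed blocks} $0\to V$ in $\cS$, with maps of degree $1$. By (b) and (c), it has a zero object and biproducts. It is additive, since the shear maps have invertible images. Let $\cA$ be its homotopy category.

By (b), each $\Map_d(X,V)$ is then an infinite loop space. For any space $\Sigma$, the group $[\Sigma,\Map_d(X,V)]$ is an additive functor of $V\in\cA$. Adjoining a line with two disjoint points $0,1$ is harmless, so we have such an object $\one\in\cA$.

Call a class in $\pi_0\Map_{(1,\dots,1)}(V_1\by\dots\by V_n,U)$ \emph{multilinear} if it becomes zero whenever one $V_i$ is replaced with $0$. Multilinear classes are closed under composition. For $n=1$, they are just the morphisms of $\cA$.

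\begin{lemma}\label{tensor}
Multilinear classes are represented by a biadditive symmetric monoidal structure on $\cA$, with unit $\one$, lying over the usual tensor product. There is a symmetric monoidal functor $\chi\mapsto A_\chi$ from the discrete group $\Z^r$ to $\cA$, lying over $\chi\mapsto L^\chi$.
\end{lemma}
\begin{proof}
For $n=0$, Lemma \ref{transfer} shows that $\one$ represents $\pi_0\Map(\pt,-)$. For $n\ge1$, let $B=(\prod_iV_i)^{[1,\dots,1]}$. By (d),
\[
\pi_0\Map_{(1,\dots,1)}\Bigl(\prod_iV_i,U\Bigr)=\pi_0\Map(\pt,U)\oplus\Hom_\cA(B,U).
\]
The commuting idempotents $V_i\to0\to V_i$ split the left side into the groups of multilinear classes on the subfamilies of $(V_i)$. By induction, those for proper non-empty subfamilies are represented by a split subobject of $B$. Its cokernel exists by (c), and represents multilinear classes on the whole family.

Invertibility is detected on images, so a multilinear class is universal whenever its image is. Universal classes are therefore closed under composition, and this gives the symmetric monoidal structure. For the same reason $\ten$ preserves direct sums, so it is biadditive.

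Let $L\in\cA$ have rank $1$. Consider the data of a pointed line $L'$, a map $L'\by L\to\one$ of degree $(1,1)$, and a factorisation through $0$ of its restriction to
\[
L'\by0\leftarrow0\by0\to0\by L.
\]
Over any simplicial ring, this amounts to a line $L'$ and a pairing $L'\ten L\to\one$. Where the pairing is perfect, such data are unique. So adjoining them is harmless, and $L$ is invertible in $\cA$.

The composite $q\colon L\to L\by L\to L\ten L$ is fixed by the symmetry of $L\ten L$. Let $\iota\colon L\to L$ be a degree $2$ lift of the identity, which exists by multiplying by the constant map $L\to0\xrightarrow{1}\one$. Then $(\iota,q)$ is a lift of the Veronese map. By (d), degree $1$ maps out of $L\ten L$ are therefore determined by their composites with $q$. So the symmetry of $L\ten L$ is the identity.

The lines in $K_0$ thus generate a strict Picard groupoid, which gives the functor.
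\end{proof}

Fix a block $X$ of $\cS$ and a finite complex $\Sigma$. Lemma \ref{tensor} makes
\[
\bigoplus_{d\in\N,\ \chi\in\Z^r}[\Sigma,\Map_d(X,A_\chi)]
\]
a commutative algebra over the graded commutative ring $\Lambda^\Sigma:=\bigoplus_\chi[\Sigma,\Map(\pt,A_\chi)]$. Distributivity holds because natural maps between additive functors are additive. Precomposition with a map of degree $e$ is an algebra homomorphism, multiplying $d$ by $e$.

Let $t\in\pi_0\Map_1(X,\one)$ be the constant map $X\to0\xrightarrow{1}\one$. Maps out of products of copies of $0$ are determined by restriction to $\pt$, so $t^e$ is the constant map $1$ of degree $e$. Hence $f^*t=t^e$ whenever $f$ has degree $e$.

Now take $X=\bigoplus_jA_{\chi_j}$, with projections $x_j$. Applying Lemma \ref{constr}(e) to the universal polynomial $\sum_\alpha c_\alpha x^\alpha t^{d-|\alpha|}$ gives
\begin{equation}\label{polys}
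[\Sigma,\Map_d(X,A_\psi)]=\bigoplus_{|\alpha|\le d}\Lambda^\Sigma_{\psi-\sum_j\alpha_j\chi_j}\,x^\alpha t^{d-|\alpha|}.
\end{equation}

\subsection{Coherence}

\begin{theorem}\label{pin}
Let $J$ be a finite poset, and $C\colon J\to\Poly_r^{\mathrm{op}}$ a diagram. Then there are a harmless inclusion $K_0\subset K$ and a map $J\to K$, such that the resulting diagram in $\cF(BG)$ is $C$, for a suitable choice of degrees.
\end{theorem}
\begin{proof}
It suffices to lift $C$ to $\cS$.

\emph{Step 1: removing the degree bounds.} Let $\cS'$ be the $\infty$-category of pairs $(X,n)$, with $X$ a block of $\cS$ and $n\in\N$. The space of maps $(X,n)\to(X',n')$ is $\Map_{2^{n'-n}}(X,X')$ for $n'\ge n$, and is empty otherwise.

For $X=\bigoplus_jA_{\chi_j}$, the map $(tx_j)_j\colon X\to X$ has degree $2$. It defines an ind-object
\[
\hat X=\bigl((X,0)\to(X,1)\to\cdots\bigr)
\]
of $\cS'$. On the groups \eqref{polys}, the transition map for $\hat A_\psi$ is multiplication by $t^d$. Therefore
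\[
[\Sigma,\Map((X,n),\hat A_\psi)]=\Lambda^\Sigma[x_j/t]_\psi.
\]
The transition maps for $\hat X$ fix $x_j/t$. So the same formula describes $[\Sigma,\Map(\hat X,\hat A_\psi)]$, and composition is given by substitution of polynomials.

Using polynomials with integer coefficients, we obtain a functor
\[
\Poly_r^{\mathrm{op}}\to\mathrm{Ho}(\mathrm{Ind}\,\cS'),\qquad X\mapsto\hat X.
\]

\emph{Step 2: obstruction theory.} The mapping spaces between the $\hat X$ are simple. So the obstructions to lifting this functor through their Postnikov towers lie in the Baues--Wirsching cohomology groups
\[
\H^{i+2}(\Poly_r^{\mathrm{op}};\pi_i\Map),\qquad i\ge1.
\]
See \cite{DKS} and \cite{HPN}, and \cite{BJ} for $i=1$.

To identify the coefficients, take $\Sigma=S^i$. Then $\Lambda^\Sigma=\Lambda^{\pt}\oplus M$, where $M=\bigoplus_\chi\pi_i\Map(\pt,A_\chi)$. The ideal $M$ has square zero, because two of its elements can be supported on opposite hemispheres. Substitution of polynomials over this ring obeys the chain rule. So the coefficient system sends $B\to B'$ in $\Poly_r$ to the group of degree $0$ derivations $B\to B'\ten M$.

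The obstruction group is thus $\H^{i+2}\Theta^0_r(M)$, which vanishes by Theorem \ref{rigid}. We obtain a functor of $\infty$-categories $\Poly_r^{\mathrm{op}}\to\mathrm{Ind}\,\cS'$, and hence a diagram $\hat C\colon J\to\mathrm{Ind}\,\cS'$.

\emph{Step 3: restoring the degree bounds.} We construct $C'\colon J\to\cS'$ and a transformation $C'\to\hat C$ whose components are the canonical maps $(C_j,n_j)\to\hat C_j$. Proceed by induction along a linear extension of $J$. At $j$, we have a cocone from the finite diagram $C'|_{J_{<j}}$ to $\hat C_j$. By compactness, it factors through $(C_j,n_j)$ for large $n_j$.

Forgetting the $n_j$ gives a diagram in $\cS$. Its underlying polynomial maps are those of $C$.
\end{proof}

\section{Derived moduli of polarised varieties}\label{mainsn}

\subsection{Finite presentations}

\begin{definition}
A derived scheme $Z$ of finite presentation is \emph{projective over an affine scheme} if its classical truncation is projective over a finitely generated ring, and some line bundle on $Z$ is ample on that truncation.

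A derived stack over $BG$ is \emph{cellular} if it is an open substack of $[\Spec R/G]$, for a $\Z^r$-graded simplicial ring $R$ obtained from $\Z$ by attaching finitely many homogeneous cells.
\end{definition}

Given a connective complex $F$ and a map $F\to\O_{Y'}$, its \emph{zero locus} is the relative spectrum of $\O_{Y'}\ten^{\mathbf L}_{\LSymm F}\O_{Y'}$.

\begin{lemma}\label{cell}
If $Y'$ is cellular, then so is the zero locus of any map $L^\chi[i]\to\O_{Y'}$ with $i\ge0$.
\end{lemma}
\begin{proof}
Let $Y'$ be the union of the non-vanishing loci of homogeneous elements $f_1,\dots,f_m\in\pi_0R$. Let $I_s$ be the fibre of the map from $R$ to the Koszul complex on $f_1^s,\dots,f_m^s$. It is a finite complex of graded free modules in degrees $\ge0$, and restricts to $\O_{Y'}$. For graded modules $C,C'$ with $C$ perfect, we have
\begin{equation}\label{extend}
\oR\Hom_{Y'}(C,C')=\varinjlim_s\oR\Hom_R(I_s\ten C,C').
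\end{equation}
So the map extends to $I_s\ten L^\chi[i]\to R$ for some $s$. The zero locus of this extension is obtained by attaching finitely many cells.
\end{proof}

The next proof follows the pattern of Wall's finiteness argument. The last step needs care, because Frobenius twists can obstruct attaching the final cell in small characteristics. We avoid them by breaking that cell into very positive pieces.

\begin{proposition}\label{present}
Let $Z$ be connected and projective over an affine scheme. Then there are a product $Y\to Z$ of flag bundles and a map $Y\to BG$, for some $r$, such that $Y$ is cellular.
\end{proposition}
\begin{proof}
Resolving by sums of line bundles shows that $[\bL^{Z/\Z}]\in K_0(Z)$ is the difference of the classes of two vector bundles. Let $Y$ be the product of their full flag bundles. Then $[\bL^{Y/\Z}]$ is an integral combination of classes of line bundles.

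Choose $Y\to BG$ so that the $L^\chi$ include these line bundles, and also an ample bundle $L$. Replacing $L$ by a power, choose sections $f_1,\dots,f_m$ whose non-vanishing loci are affine and cover $Y$. Thus $Y$ has cohomological dimension less than $m$.

\emph{Step 1: approximation.} Finitely many sections of the $L^\chi$, including the $f_j$, give a closed immersion of $Y$ in an open substack $Y_0$ of some $[\mathbb A^N/G]$.

Suppose that $Y$ is closed in a cellular stack $Y_n$, with $n$-connective ideal $\sI$. Since $Y_n$ is quasi-affine over $BG$, finitely many maps $L^\chi[n]\to\sI$ generate the coherent sheaf $\pi_n\sI$. Their zero locus $Y_{n+1}$ is cellular, and contains $Y$ with $(n+1)$-connective ideal.

Take $Y'=Y_{2m}$. The conormal complex $\sN=\bL^{Y/Y'}[-1]$ is perfect and $2m$-connective. Its class lies in the subgroup of $K_0(Y)$ generated by the $L^\chi$.

\emph{Step 2: resolving the conormal complex.} By a \emph{complex of line bundles in degrees $\ge\nu$}, we mean an object with a finite increasing filtration whose quotients are $F_\nu[\nu],F_{\nu+1}[\nu+1],\dots$, with each $F_i$ a finite sum of bundles $L^\chi$.

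Consider finite cell modules over the connective graded ring $\tau_{\ge0}\bigoplus_\chi\RG(Y,L^\chi)$. By \eqref{extend}, their restrictions form a triangulated subcategory of the perfect complexes on $Y$. It is dense, since the $L^\chi$ generate. By Thomason's theorem \cite{Tho}, membership of a dense triangulated subcategory is detected in $K_0$. So $\sN$ is the restriction of a finite cell module $C$.

Suppose that the lowest cells $F_i[i]$ of $C$ have $i\le m$. The map $F_i[i]\to C$ vanishes on $Y$, by the bound on cohomological dimension. By \eqref{extend}, it extends over the Koszul complex on the $f_j^s$, tensored with $F_i[i]$. The cone of this extension still restricts to $\sN$, and has cells only in degrees $>i$. Repeating this, we make $\sN$ a complex of line bundles in degrees $\ge m+1$.

The $N$th power of the irrelevant ideal of $\bP^{m-1}_\Z$ has a linear resolution. Dualising it and pulling back along $(f_j)$ gives an exact complex
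\[
0\to\O\to(L^N)^{\oplus b_0}\to(L^{N+1})^{\oplus b_1}\to\dots\to(L^{N+m-1})^{\oplus b_{m-1}}\to0.
\]
Tensoring with it, we make $\sN$ a complex of line bundles in degrees $\ge2$. All of these bundles have the form $L^\chi\ten L^N$, with $\chi$ in a finite set independent of $N$.

\emph{Step 3: attaching the remaining cells.} Take $N$ large. Suppose that $Y$ is closed in a cellular stack with the same classical truncation, with conormal complex $\sN'$ the part of $\sN$ in degrees $\ge\nu$, for some $\nu\ge2$. We claim that $F_\nu[\nu]\to\sN'$ lifts to the ideal $\sI$.

The ideal $\sI$ has a convergent filtration with quotients $\LSymm^d\sN'$ for $d\ge1$, and the $d$th quotient is $(\nu+2d-2)$-connective (\cite{Qui}; \cite{SAG} \S25.2). It suffices to show that
\[
\RG(Y,F_\nu^\vee\ten\LSymm^d\sN')
\]
is $\nu$-connective for all $d\ge2$.

For $2d-2\ge m$, this follows from the bound on cohomological dimension. For each of the remaining $d$, the coefficient complex is an iterated extension of objects $L^\chi\ten L^{(d-1)N}[i]$. Here $i\ge\nu$, and $\chi$ lies in a finite set independent of $N$. For large $N$, Serre vanishing for the sheaves $\pi_j\O_Y$ with $j<m$ shows that $\RG(Y,L^\chi\ten L^{(d-1)N})$ is connective. This proves the claim.

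The zero locus of the lift is cellular. It contains $Y$, with conormal complex the part of $\sN$ in degrees $\ge\nu+1$. After finitely many steps the conormal complex vanishes, and the closed immersion is an equivalence.
\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $Z$ be a connected derived scheme of finite presentation over $\Z$, projective over an affine scheme. Then $Z$ carries a universal marked family $\pi\colon X\to Z$. It satisfies $\oR\pi_*\bT_{X/\Z}\simeq0$, and has a polarisation for which
\[
Z\by B\bG_m\to\Pol
\]
is an open immersion.
\end{theorem}
\begin{proof}
Take $Y\to Z$ as in Proposition \ref{present}, with $Y$ open in $[\Spec R/G]$.

\emph{Step 1: a universal diagram on $Y$.} The ring $R$ has a quasi-free model with finitely many non-degenerate generators, all in levels $\le n$ for some $n$. It is therefore the homotopy colimit of its levels over $\Delta_{\le n}^{\mathrm{op}}$. By \cite{HA} Lemma 1.2.4.17, we may replace $\Delta_{\le n}$ with the poset $J$ of non-empty subsets of $\{0,\dots,n\}$. Thus $[\Spec R/G]$ is the limit over $BG$ of a diagram $C\colon J\to\Poly_r^{\mathrm{op}}$.

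Take $K$ as in Theorem \ref{pin}, so that $BG\to\cF^K$ is \'etale. Form $K'$ by attaching to $K$ a cone on $J$, with initial vertex $\pt$. Then
\[
BG\by_{\cF^K}\cF^{K'}\simeq\varprojlim_JC\simeq[\Spec R/G].
\]
Hence $Y\to\cF^{K'}$ is \'etale.

Now take two points of $Y(k)$, and lift them to $(\Spec R)(k)$. The corresponding $K'$-diagrams agree on $K$. By harmlessness, an isomorphism between them is determined by its restriction to $K_0$. It is therefore the action of an element of $G(k)$, carrying one lift to the other. Since $Y$ is a derived scheme, this gives (U2).

By Proposition \ref{compact}, $Y$ carries a universal marked family $\rho\colon X\to Y$.

\emph{Step 2: descent to $Z$.} Since $\oR\rho_*\O_X=\O_Y$, there is an exact triangle
\[
\oR\rho_*\bT_{X/\Z}\to\bT_{Y/\Z}\to\oR\rho_*T_{X/Y}[1],
\]
whose second map is the Kodaira--Spencer map. So (U1) says exactly that $\oR\rho_*\bT_{X/\Z}\simeq0$. The composite $\pi\colon X\to Z$ then satisfies $\oR\pi_*\bT_{X/\Z}\simeq0$. It is a marked family, using the marking of $\rho$ and the standard line bundles on the flag varieties. So it also satisfies (U1).

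A marked isomorphism $X_z\to X_{z'}$ descends to an isomorphism $\phi\colon Y_z\to Y_{z'}$. It induces marked isomorphisms $X_y\to X_{\phi(y)}$. By (U2) for $\rho$, we have $\phi(y)=y$, and these isomorphisms are identities. Thus $\pi$ satisfies (U2).

\emph{Step 3: the polarisation.} Let $\Pi$ be the Picard lattice of the fibres, with its intersection form of degree $e=\dim X/Z$. Choose a compact ball in $\Pi\ten\mathbb R$ consisting of classes which are ample on every fibre. For $h$ in this ball, the Hodge index theorem shows that
\[
x\mapsto2(x\cdot h^{e-1})^2/h^e-x^2\cdot h^{e-2}
\]
is positive definite.

Hence only finitely many automorphisms of $\Pi$ preserve the intersection form and fix some point of the ball. Choose a rational point $h$ of the ball fixed by none of them except the identity, and polarise $X$ by a multiple of $h$. Every isomorphism of polarised geometric fibres is then marked.

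The map $Z\by B\bG_m\to\Pol$ is \'etale, by (U1) and because $\oR\pi_*\O_X=\O_Z$. By (U2), it is fully faithful on groupoids of geometric points. It is therefore an open immersion.
\end{proof}

Following \cite{Vak}, define a \emph{singularity type} to be an equivalence class of pointed derived schemes, under the relation generated by smooth pointed morphisms. We consider derived schemes which are locally almost of finite presentation over $\Z$.

\begin{corollary}\label{murphy}
The singularity type of $(Z,z)$ occurs on $\Pol$ if and only if $\bL^{Z/\Z}$ is perfect near $z$.
\end{corollary}
\begin{proof}
The cotangent complex of $\Pol$ is perfect, and this property is invariant under smooth morphisms. Conversely, perfectness implies that a connected affine neighbourhood of $z$ is of finite presentation, and Theorem \ref{main} applies to it.
\end{proof}

\begin{corollary}\label{belyi}
Let $V$ be a smooth projective variety over a number field $F$. Then there is a smooth projective morphism $X\to V$ with rational fibres such that
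\[
\H^i(X,T_X)=0\quad\text{for all }i\ge0.
\]
The variety $X$ is birational to $V\by\bP^e$ for some $e$.
\end{corollary}
\begin{proof}
Spread $V$ out to a smooth projective scheme $Z$ over a localisation of $\O_F$ which is \'etale over $\Z$. Apply Theorem \ref{main}, and restrict to $F$. Then $\oR\pi_*T_X\simeq0$, and the generic fibre of $\pi$ is rational over the function field of $V$.
\end{proof}

\subsection{Examples}

\begin{example}[Prescribed tangent cohomology]
Given integers $h_1,\dots,h_n\ge0$, take
\[
Z=\Spec\LSymm\Bigl(\bigoplus_i\Z^{h_i}[i-1]\Bigr).
\]
The fibre over the origin is a smooth projective scheme over $\Z$, with $\H^i(T)$ free of rank $h_i$ for $1\le i\le n$, and zero otherwise. In every characteristic, its derived deformation ring is a completed free simplicial ring.
\end{example}

\begin{example}[Complete intersections]
A classical scheme of finite type over $\Z$ which is a local complete intersection is of finite presentation as a derived scheme. If it is connected and projective over an affine scheme, it is therefore a derived moduli space, with no excess obstructions. For $Z=\Spec\Z/p^n$, we obtain a rational variety over $\bF_p$ which lifts to $\Z/p^n$ and no further. It has $\H^2(T)=\bF_p$, and $\H^i(T)=0$ for all $i\ne2$.
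\end{example}

\begin{example}[Divided power relations]
The homotopy ring of $\LSymm(\Z[2])$ is the divided power algebra on a class $x$ of degree $2$. Attach a cell along $\gamma_p(x)$. Theorem \ref{main} gives a variety over $\bF_p$ whose tangent cohomology has dimension $1$ in degrees $3$ and $2p+2$, and vanishes otherwise. Its derived deformation ring has the single relation $\gamma_p(x)=0$. This relation is not a polynomial one, since $x^p=p!\,\gamma_p(x)$ already vanishes modulo $p$.
\end{example}

\begin{remark}
The proof gives no bound on the dimension of the fibres of $X\to Z$, because the simplicial set $K$ of Theorem \ref{pin} is found by compactness. The dimension must grow with $Z$, since the cotangent complex of $\Pol$ at a $d$-fold has Tor-amplitude at most $d-1$. We do not determine which derived singularities occur in a given dimension, or for canonically polarised varieties.
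\end{remark}

\begin{thebibliography}{FFSS}

\bibitem[AZ]{AZ} P. Achinger and M. Zdanowicz. Some elementary examples of non-liftable varieties. \emph{Proc. Amer. Math. Soc.} 145 (2017).

\bibitem[BJ]{BJ} H.-J. Baues and M. Jibladze. Classification of abelian track categories. \emph{$K$-Theory} 25 (2002).

\bibitem[BL]{BL} D. Bragg and M. Lieblich. Murphy's law for algebraic stacks. arXiv:2402.00862.

\bibitem[Bre]{Bre} L. Breen. Extensions du groupe additif. \emph{Publ. Math. IH\'ES} 48 (1978).

\bibitem[CR]{CR} A. Chatzistamatiou and K. R\"ulling. Higher direct images of the structure sheaf in positive characteristic. \emph{Algebra Number Theory} 5 (2011).

\bibitem[Dja]{Dja} A. Djament. Groupes d'extensions et foncteurs polynomiaux. \emph{J. London Math. Soc.} 92 (2015).

\bibitem[DT]{DT} A. Djament and A. Touz\'e. Homology of strict polynomial functors over $\bF_p$-linear additive categories. arXiv:2407.10502.

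\bibitem[DKS]{DKS} W. G. Dwyer, D. M. Kan and J. H. Smith. An obstruction theory for simplicial categories. \emph{Indag. Math.} 48 (1986).

\bibitem[FFSS]{FFSS} V. Franjou, E. M. Friedlander, A. Scorichenko and A. Suslin. General linear and functor cohomology over finite fields. \emph{Ann. of Math.} 150 (1999).

\bibitem[FLS]{FLS} V. Franjou, J. Lannes and L. Schwartz. Autour de la cohomologie de Mac Lane des corps finis. \emph{Invent. Math.} 115 (1994).

\bibitem[FS]{FS} E. M. Friedlander and A. Suslin. Cohomology of finite group schemes over a field. \emph{Invent. Math.} 127 (1997).

\bibitem[Gow]{Gow} R. A. Goward, Jr. A simple algorithm for principalization of monomial ideals. \emph{Trans. Amer. Math. Soc.} 357 (2005).

\bibitem[HPN]{HPN} Y. Harpaz, J. Nuiten and M. Prasma. On $k$-invariants for $(\infty,n)$-categories. arXiv:2011.12723.

\bibitem[KR]{KR} A. A. Khan and D. Rydh. Virtual Cartier divisors and blow-ups. arXiv:1802.05702.

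\bibitem[LM]{LM} S. Li and S. Mondal. On endomorphisms of the de Rham cohomology functor. arXiv:2109.04303.

\bibitem[LS]{LS} C. Liedtke and M. Satriano. On the birational nature of lifting. \emph{Adv. Math.} 254 (2014).

\bibitem[Lur1]{HA} J. Lurie. \emph{Higher Algebra}. 2017.

\bibitem[Lur2]{SAG} J. Lurie. \emph{Spectral Algebraic Geometry}. 2018.

\bibitem[Lur3]{Ker} J. Lurie. \emph{Kerodon}. \texttt{https://kerodon.net}.

\bibitem[Mn\"e]{Mne} N. E. Mn\"ev. The universality theorems on the classification problem of configuration varieties and convex polytopes varieties. In \emph{Lecture Notes in Math.} 1346, Springer, 1988.

\bibitem[Mon]{Mon} S. Mondal. $\bG_a^{\mathrm{perf}}$-modules and de Rham cohomology. arXiv:2101.03146.

\bibitem[Pri]{Pri} J. P. Pridham. Derived moduli of schemes and sheaves. arXiv:1011.2742.

\bibitem[Qui]{Qui} D. Quillen. On the (co-)homology of commutative rings. In \emph{Proc. Sympos. Pure Math.} 17, Amer. Math. Soc., 1970.

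\bibitem[Tho]{Tho} R. W. Thomason. The classification of triangulated subcategories. \emph{Compositio Math.} 105 (1997).

\bibitem[TV]{hag2} B. To\"en and G. Vezzosi. Homotopical algebraic geometry II: geometric stacks and applications. \emph{Mem. Amer. Math. Soc.} 193 (2008).

\bibitem[Tou]{Tou} A. Touz\'e. Troesch complexes and extensions of strict polynomial functors. arXiv:1005.3133.

\bibitem[Vak]{Vak} R. Vakil. Murphy's law in algebraic geometry: badly-behaved deformation spaces. \emph{Invent. Math.} 164 (2006).

\end{thebibliography}
\end{document}
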